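\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Simple curves on surfaces: uniform estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count simple closed curves of length at most $L$ on an orientable
surface of finite type with an arbitrary Riemannian metric. Let
$\Lambda$ be the length of a shortest filling graph. We show that
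Mirzakhani's asymptotic formula holds with relative error
$O((\Lambda/L)^\kappa)$, with constants depending only on the topology,
and that the range $L/\Lambda\to\infty$ is optimal. We also prove
Rivin's two-sided estimate, by an elementary argument, in a form that
is uniform in both the metric and the topology.
\end{abstract}

\maketitle

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, and put
\[
\xi=3g-3+n,\qquad d=2\xi .
\]
We assume that $\xi\ge1$. A surface with boundary is replaced by its
interior, so that $n$ counts both cusps and boundary components. A
\emph{curve} is an isotopy class of simple loops bounding neither a
disk nor a once-punctured disk. A \emph{multicurve} is a sum, possibly
empty, of disjoint curves with positive integer weights.

Let $X$ be any Riemannian metric on $S$, complete or not. The length
$\ell$ of a curve is the infimum of the lengths of its representatives,
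and $\ell$ is extended additively to multicurves. For a hyperbolic
metric, the curves are the simple closed geodesics other than the
boundary components. We write $\N(L,X)$ for the number of curves, and
$\M(L,X)$ for the number of multicurves, of length at most $L$.

The metric enters our estimates through two numbers only. The first is
\[
B(X)=\lim_{L\to\infty}L^{-d}\M(L,X),
\]
the Thurston volume of the unit ball of $\ell$. For the second, call an
embedded finite graph \emph{filling} if its complementary regions are
disks and once-punctured disks, and let $\Lambda(X)$ be the infimum of
the lengths of the filling graphs.

\begin{main}\label{thmA}
There is an absolute constant $C$ such that, for every $S$, every
metric $X$ on $S$ and every $L\ge C\Lambda(X)$,
\[
C^{-d}B(X)L^d\le \N(L,X)\le C^{d}B(X)L^d .
\]
\end{main}

When the topology is fixed, there is a uniform asymptotic formula. Let
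$\Mod(S)$ be the mapping class group, which is allowed to permute the
punctures.

\begin{main}\label{thmB}
There are $C,\kappa>0$, depending only on $S$, with the following
property. For every $\Mod(S)$-invariant set $\OO$ of multicurves there
is a number $\cc(\OO)$ such that, for every metric $X$ on $S$ and every
$L\ge\Lambda(X)$,
\[
\left|\frac{\#\{x\in\OO:\ \ell(x)\le L\}}{B(X)L^d}-\cc(\OO)\right|
\le C\left(\frac{\Lambda(X)}{L}\right)^{\kappa}.
\]
\end{main}

One may take for $\OO$ a single topological type, or the set of all
curves. In the latter case we write $\cc$ for $\cc(\OO)$; it is
positive by Theorem~\ref{thmA}. For example, for every Riemannian
metric on a closed surface and every $L\ge4g\diam X$,
\begin{equation}\label{closedcase}
\N(L,X)=\cc\,B(X)\,L^{6g-6}
\left(1+O_g\!\left(\Bigl(\frac{\diam X}{L}\Bigr)^{\kappa}\right)\right).
\end{equation}
Similarly, for every complete hyperbolic surface of finite area and
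systole at least $\epsilon$, whatever its topology, and every
$L\ge C_\epsilon d$,
\begin{equation}\label{thickcase}
\left(\frac{L}{C_\epsilon d}\right)^{d}\le\N(L,X)\le
\left(\frac{C_\epsilon L}{d}\right)^{d}.
\end{equation}

Theorem~\ref{thmB} gives an asymptotic formula whenever
$L/\Lambda\to\infty$. We show in Theorem~\ref{sharp} that, already for
hyperbolic metrics, no fixed lower bound on $L/\Lambda$ suffices, and
that the error cannot decay faster than a power of $\Lambda/L$. An
exponential factor in the lower bound of Theorem~\ref{thmA} is also
unavoidable, since $\cc=(8/\pi^2)^{n+o(n)}$ for punctured spheres
\cite{dgzz1,dgzz2}.

We now recall what was known. Birman and Series \cite{bs} bounded
$\N(L,X)$ by a polynomial in $L$; see also Rees \cite{rees}. McShane
and Rivin \cite{mr} found its asymptotics on the punctured torus. Rivin
\cite{rivin} gave the estimate $c_1L^d\le\N(L,X)\le c_2L^d$ for every
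hyperbolic surface, with constants depending on $X$. Mirzakhani
\cite{mirz} then proved the asymptotic formula for each topological
type, and the numbers $\cc(\OO)$ are her frequencies. Erlandsson,
Parlier and Souto \cite{eps} extended the formula to Riemannian
metrics. Eskin, Mirzakhani and Mohammadi \cite{emm} obtained the error
term $O_X(L^{d-\kappa})$ on closed surfaces of negative curvature.

In these asymptotic results the metric is fixed before $L$ tends to
infinity, so they do not say at what length the formula sets in. The
closest work on this question is that of He \cite{he}. For nonpositively
curved metrics of area one, with given topology and boundary lengths,
she proves that $\N(L,X)\ge cL^d$ once $L$ exceeds some function of the
systole. She also discusses an explicit version of Rivin's bound due to
Aougab, Lahn, Loving and Miller, and points out a gap in the
connectivity argument of \cite{rivin}. Nothing below depends on that
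argument.

The paper is arranged as follows. Section~\ref{basics} collects the
facts we need about lengths and laminations. Theorem~\ref{thmA} is
proved in Sections~\ref{connected} and~\ref{multi}, by twisting each
multicurve into a connected curve from which it can almost be
recovered. Section~\ref{onetrack} counts the points of $\OO$ in a single
train track chart. In Section~\ref{arbitrary} we tile most of the ball
$\{\ell\le L\}$, however degenerate it is, by pieces to which that count
applies, and so prove Theorem~\ref{thmB}. Section~\ref{examples} treats
the examples, the lengths below $\Lambda$, and sharpness.

\medskip
\noindent{\bf Notation.} We usually omit $X$. Unless indicated
otherwise, constants are absolute in Sections~\ref{connected}
and~\ref{multi}, and depend only on $S$ elsewhere. They never depend on
the metric, and they may change from line to line, as may the exponent
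$\kappa>0$. The length of a graph $G$ is $|G|$, and $i(\cdot,\cdot)$ is
the geometric intersection number.

\section{Background}\label{basics}

\begin{theorem}\label{taut}
For every $\epsilon>0$, any finite family of curves, repetitions
allowed, has representatives which are pairwise in minimal position and
whose lengths are within $\epsilon$ of the infima.
\end{theorem}

\begin{proof}
Start with nearly shortest representatives in general position. If two
are not in minimal position, they bound a bigon whose interior misses
both \cite{fm}. Exchange its sides and round the corners. This
preserves the isotopy classes, changes the total length as little as we
like, and lowers the total number of crossings.
\end{proof}

We call such representatives \emph{taut}, and we suppress $\epsilon$.
The minimal position of two multicurves without common components is
unique up to ambient isotopy \cite{fm}, so any picture of such a pair
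in minimal position may be assumed taut.

A fixed curve $\delta$ has a collar of positive width, so $\ell$ is at
least a positive multiple of $i(\cdot,\delta)$. Using finitely many
$\delta$ that fill $S$, we see that $\M(L)$ is finite and is
$O_X(L^d)$. A filling graph crosses every collar, so $\Lambda>0$.

For train tracks and the space $\ML$ of measured laminations we follow
\cite{ph}. The cone $V(\tau)$ of weights on a track $\tau$ embeds in
$\ML$, and its integer points are the multicurves carried by $\tau$.
The Thurston measure $\mu$ is Lebesgue measure on each $d$-dimensional
cone, normalized so that the integer points have covolume one. The
complete standard tracks of a pants decomposition, made trivalent, form
an \emph{atlas}: a finite family of birecurrent tracks whose cones are
$d$-dimensional, cover $\ML$, and have disjoint interiors. By
transverse recurrence, for each track $\tau$ of the atlas there is a
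multicurve $\delta_\tau$ which meets a neighborhood of $\tau$ in ties,
crosses every branch, and is in minimal position with every multicurve
carried by $\tau$.

A triangulation has a \emph{dual track}, with one branch across each
edge and one cutting off each corner of each triangle. It carries the
normal multicurves. Edge weights $a,b,c$ on a triangle give the corner
weights $(a+b-c)/2$, $(b+c-a)/2$ and $(c+a-b)/2$. It is not a train
track in the strict sense, since the region around a vertex has no
cusps.

The next fact is well known in negative curvature; see \cite{emm}.

\begin{theorem}\label{convex}
If $x$ and $y$ are integer weights on a train track, then
$\ell(x+y)\le\ell(x)+\ell(y)$. The same holds on the dual track of an
ideal triangulation, if peripheral components are ignored.
\end{theorem}

\begin{proof}
Common and peripheral components cross nothing and can be set aside.
Draw $x$ and $y$ transverse to the ties with as few crossings as
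possible. The sides of a bigon would be homotopic train paths, so they
would follow the same branches, and exchanging them would remove two
crossings. Thus the picture is in minimal position and may be assumed
taut. One obtains $x+y$ from it by resolving the crossings.
\end{proof}

Consequently $\ell$ extends to a homogeneous convex function on each
cone: take the infimum of $\sum a_j\ell(x_j)$ over all expressions
$x=\sum a_jx_j$ with $a_j\ge0$ and $x_j$ integral. The extension is
continuous in the interior of the cone. So $\ell$ is well defined and
continuous on an open subset of $\ML$ of full measure, and statements
about lengths of laminations refer to that subset. We have
$\mu\{\ell\le L\}=BL^d$, with $0<B<\infty$.

\begin{lemma}\label{round}
Let $W$ be a vector space with a lattice $W_{\mathbb Z}$ of covolume
one, and let $\ell$ be homogeneous and convex on a convex cone
$V\subset W$. Suppose that $\ell\le a$ on a compact set $Q\subset V$
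with $Q+W_{\mathbb Z}=W$. Put $K_L=\{x\in V:\ell(x)\le L\}$. Then
\[
\#(K_L\cap W_{\mathbb Z})\le\vol K_{L+a},\qquad
\vol K_L\le\#(K_{L+a}\cap W_{\mathbb Z}).
\]
\end{lemma}

\begin{proof}
Choose a fundamental domain $Q_0\subset Q$. The sets $x+Q_0$ with
$x\in K_L\cap W_{\mathbb Z}$ are disjoint and lie in $K_{L+a}$. The
sets $x-Q_0$ with $x\in K_{L+a}\cap W_{\mathbb Z}$ cover $K_L$.
\end{proof}

Given a curve $\delta$ and a lamination $x$ crossing it, let $x^s$ be
obtained by adding $s$ to the Dehn--Thurston twist coordinate of $x$
about $\delta$. This defines a flow which preserves $\mu$.

\begin{theorem}\label{twist}
We have $\ell(x^s)\le\ell(x)+|s|\ell(\delta)$ and, for every curve
$\beta$,
\[
\bigl|\,i(x^s,\beta)-|s|\,i(\delta,\beta)\bigr|\le i(x,\beta).
\]
\end{theorem}

\begin{proof}
By homogeneity and continuity we may take $x$ and $s$ integral. Then
$x^s$ is obtained by resolving, in a consistent direction, the
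crossings of $x$ with $|s|$ copies of $\delta$. This gives both upper
bounds. The inequality $|s|\,i(\delta,\beta)\le i(x,\beta)+i(x^s,\beta)$
is stated by Luo just after Proposition~2.1 of \cite{luo}.
\end{proof}

We shall use the following observation twice.
\begin{itemize}
\item[$(*)$] Let $Z\subset S$ be a compact connected subsurface
containing a loop which is neither trivial nor peripheral. Then either
some component of $\partial Z$ is a curve, or all complementary regions
of $Z$ are disks and once-punctured disks.
\end{itemize}
Indeed, a disk or once-punctured disk bounded by a component of
$\partial Z$ cannot contain $Z$.

For a family $\F$ of curves, let $\F^\perp$ be the set of curves that
cross no member of $\F$. It is determined by the subsurface filled by
$\F$. Hence there is a number $J=J(S)$ such that a strictly decreasing
chain of sets $\F^\perp$ has at most $J$ terms.

\begin{lemma}\label{dichotomy}
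Let $x\in\ML$, and let $\F$ be a nonempty family of curves $\alpha$
with $\ell(\alpha)\le H$ and $i(x,\alpha)\le m$. Then either
$\ell(x)\le2J^2Hm$, or there is $\beta\in\F^\perp$ with
$\ell(\beta)\le2JH$ and $i(x,\beta)\le2Jm$.
\end{lemma}

\begin{proof}
Without changing $\F^\perp$, we may assume that $\F$ has at most $J$
members. By homogeneity and continuity we may take $x$ integral. Make
$x$ and $\F$ taut together, and apply $(*)$ to a component $Z$ of a thin
neighborhood of $\bigcup\F$. The boundary of $Z$ has length at most
$2JH$ and meets $x$ at most $2Jm$ times. If it contains a curve, take
that for $\beta$. Otherwise $\F$ cuts $x$ into at most $Jm$ arcs, lying
in disks and once-punctured disks. These arcs can be pushed disjointly
to the boundaries of their regions, each going around at most once.
\end{proof}

\section{Connected curves}\label{connected}

\begin{theorem}\label{inject}
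For every $L\ge0$,
\[
\M(L)\le1+(2^\xi-1)\,\N(17L+2\Lambda).
\]
\end{theorem}

We first find a short curve which crosses every component of a given
multicurve. The last step of the proof is the usual argument for
Kotzig's theorem on Euler tours \cite{kotzig}.

\begin{lemma}\label{dual}
Let $\alpha_1,\dots,\alpha_k$ be distinct disjoint curves. There is a
curve $\beta$ with $i(\beta,\alpha_j)=2$ for all $j$ and
$\ell(\beta)\le2\Lambda+5\sum_j\ell(\alpha_j)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the union of taut representatives, and let $G$ be a
nearly shortest filling graph transverse to $\alpha$. Let $Y$ be a
component of $S$ cut along $\alpha$. The graph
$(G\cap Y)\cup\partial Y$ cuts $Y$ into disks and once-punctured disks,
so it is connected and carries $\pi_1(Y)$. We find disjoint essential
arcs in $Y$, with exactly two endpoints on each boundary circle, of
total length at most $2|G\cap Y|+|\partial Y|$.

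Suppose that $Y$ has at least two boundary circles. Choose a forest
$T\subset G\cap Y$ such that $T\cup\partial Y$ becomes a tree when each
boundary circle is collapsed. A thin neighborhood of $T\cup\partial Y$
has a single boundary loop in the interior of $Y$. This loop has length
$2|T|+|\partial Y|$ and runs alongside every boundary circle. Break it
once beside each circle, and attach the two loose ends to that circle.
The resulting arcs join the circles in a cycle. Each joins two different
circles, so each is essential.

Suppose that $Y$ has one boundary circle. Collapse it and choose a
spanning tree of the graph. Each remaining edge determines an arc from
$\partial Y$ to itself, which uses no edge more than twice and is
embedded after a perturbation. Together with $\partial Y$ these arcs
generate $\pi_1(Y)$. Since $Y$ is neither a disk nor a once-punctured
disk, one of them is essential.

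There are now two endpoints on each side of each $\alpha_j$. Either of
the two ways of matching them is realized by disjoint arcs in a thin
annulus about $\alpha_j$, of total length at most $3\ell(\alpha_j)$.
Choose the matchings so that the resulting closed $1$-manifold $\beta$
has as few components as possible. The two crossings with $\alpha_j$
lie on the same component, for otherwise changing that matching would
merge two components. Hence all the arcs in one piece $Y$ lie on one
component, and so do those in adjacent pieces. Thus $\beta$ is
connected. Its arcs are essential, so it forms no bigon with $\alpha$.
Its length is at most $2|G|+2|\alpha|+3|\alpha|$.
\end{proof}

Next we need a way to recognize the curves about which a given curve has
been twisted. Fix an auxiliary complete hyperbolic metric of finite
area, and represent curves by geodesics. Fix also a reference curve
$\nu$. Suppose that $i(\gamma,\alpha)=2$. Let $\tilde\alpha$ be a lift
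of $\alpha$ to $\mathbb H^2$, with primitive translation $h$. The lifts
of $\gamma$ crossing $\tilde\alpha$ form a sequence $(\gamma_p)$ with
$h\gamma_p=\gamma_{p+2}$. Say that $\gamma$ \emph{captures} $\alpha$ if
some lift of $\nu$ crosses six consecutive $\gamma_p$. Translating by
$h$, we see that any five consecutive $\gamma_p$ are then crossed by a
lift of $\nu$. The following lemma is in the spirit of Behrstock's
inequality \cite{behr}.

\begin{lemma}\label{capture}
The curves captured by $\gamma$ are pairwise disjoint. In particular
there are at most $\xi$ of them.
\end{lemma}

\begin{proof}
Suppose that two of them have crossing lifts $\tilde\alpha$ and
$\tilde\alpha'$, with translations $h$ and $h'$. These lifts determine
two lines in the tree dual to the lifts of $\gamma$, and the lines meet.
If they shared four edges, then one of $h^{-1}h'$ and $h^{-1}h'^{-1}$
would preserve two different lifts of $\gamma$. It would be trivial,
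giving $\tilde\alpha=\tilde\alpha'$. So the common segment has at most
three edges.

The four edges by which the lines leave this segment bound four disjoint
half-planes. These contain the endpoints of $\tilde\alpha$ and
$\tilde\alpha'$, which alternate around the circle at infinity. Some
lift of $\nu$ has its endpoints in the two half-planes belonging to
$\tilde\alpha$, and another has its endpoints in the other two. These
lifts cross, although $\nu$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inject}]
Choose $\nu$ to cross each of the finitely many curves of length at most
$L$. Let $x=\sum k_j\alpha_j$ be a nonempty multicurve with
$\ell(x)\le L$. Take $\beta$ from Lemma~\ref{dual}, depending only on
the support of $x$, and set
\[
\gamma=\phi(\beta),\qquad \phi=\prod_jT_{\alpha_j}^{n_j},\qquad
n_j=\pm(k_j+5).
\]
Here $T_\alpha$ is the Dehn twist, and the signs will be chosen below.
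Twisting taut representatives gives
\[
\ell(\gamma)\le\ell(\beta)+2\sum_j(k_j+5)\ell(\alpha_j)
\le2\Lambda+17L .
\]

Fix $j$ and a lift $\tilde\alpha_j$, with translation $h$. Its endpoints
cut the circle at infinity into a left and a right arc. Identify each
with $\mathbb R$ so that $h$ acts by adding $1$. The \emph{slope} of a
geodesic crossing $\tilde\alpha_j$ is its right endpoint minus its left
endpoint.

The preimage of the support of $x$ has two complementary regions
adjacent to $\tilde\alpha_j$. For the appropriate direction of $h$, there
is a lift $\tilde\phi$ which, outside the twisting annuli, is the
identity on the left region and is $h^{n_j}$ on the right one. An
increasing homeomorphism of $\mathbb R$ which commutes with $h$ and has
a fixed point moves every point by less than $1$. Apply this to
$\tilde\phi$ on the left arc and to $h^{-n_j}\tilde\phi$ on the right
arc. It follows that $\tilde\phi$ adds $n_j$ to every slope, with an
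error less than $2$.

Fix lifts $\tilde\beta$ and $\tilde\nu$ crossing $\tilde\alpha_j$. Take
$n_j$ positive if the slope of $\tilde\beta$ is at least that of
$\tilde\nu$, and negative otherwise. As $|n_j|\ge6$, the slopes of
$\tilde\gamma=\tilde\phi\tilde\beta$ and $\tilde\nu$ differ by more than
$4$. So $\tilde\nu$ crosses $h^p\tilde\gamma$ for four consecutive
integers $p$, and therefore crosses seven consecutive lifts of $\gamma$
along $\tilde\alpha_j$. Thus $\gamma$ captures every $\alpha_j$.

By Lemma~\ref{capture}, $\gamma$ leaves at most $2^\xi-1$ possibilities
for the support of $x$. The support determines $\beta$. It then
determines the $n_j$ as well, because a nontrivial multitwist about
curves that all cross $\beta$ does not fix $\beta$; its powers change
some slope without bound. So $x\mapsto\gamma$ is at most
$(2^\xi-1)$-to-one.
\end{proof}

\section{Multicurves}\label{multi}

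\begin{theorem}\label{volume}
There is an absolute constant $C_0$ such that $\M(C_0\Lambda)\ge2$ and,
for all $L\ge0$,
\[
\M(L)\le(3d)^3B\,(L+C_0\Lambda)^d,\qquad
BL^d\le(3d)^3\,\M(L+C_0\Lambda).
\]
\end{theorem}

\begin{proof}
Take a nearly shortest filling graph. Repeatedly delete edges which
separate a disk from another region, prune the leaves, and perturb the
vertices. This gives a trivalent filling graph $G$ with $\max(n,1)$
complementary regions and $|G|\le2\Lambda$. It is dual to an ideal
triangulation if $n>0$, and to a triangulation with one vertex if $n=0$.
A normal multicurve with edge weights $x_e$ can be drawn along $G$, so
\begin{equation}\label{alongG}
\ell(x)\le2\Lambda\max_ex_e .
\end{equation}

\emph{Punctured surfaces.} There are $d+n$ edges. As in \cite{fg}, let
$W$ be the quotient of $\mathbb R^{d+n}$ by the span of the $n$
peripheral loops. Let $W_{\mathbb Z}$ be the image of the vectors with
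integral corner weights. Each class has a unique representative whose
least corner weight at each puncture is zero, so $W_{\mathbb Z}$ is in
bijection with the multicurves. By Theorem~\ref{convex}, $\ell$ extends
to a homogeneous convex function on all of $W$.

The cube $[2,4]^{d+n}$ satisfies the triangle inequalities, and even
vectors have integral corner weights. So Lemma~\ref{round} applies to
the image of this cube, with $a=8\Lambda$. This gives both inequalities,
even without the factor $(3d)^3$. Some vertex of the cube represents a
nonempty multicurve.

\emph{Closed surfaces.} There are $12g-6\le3d$ corners, and as many
half-edges, around the vertex. We claim that every multicurve has a
normal representative with at least three corners of weight zero.

Consider the representatives which avoid the vertex and have the least
total edge weight. They are normal. Choose one whose weight vector $x$
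is an extreme point of the convex hull of their finitely many weight
vectors. It has a zero corner, since it contains no loop around the
vertex. Suppose that it has at most two. They divide the half-edges into
one or two fans, and an innermost strand of $x$ runs across each fan.
Pushing this strand over the vertex trades its crossings with that fan
for crossings with the remaining half-edges. By minimality there are two
fans, of equal size. The two pushes then give minimal representatives
with weights $x+w$ and $x-w$, so $w=0$. This means that every edge has
one end in each fan. Going around a triangle without a zero corner, we
would change fans exactly three times, which is impossible. Such a
triangle exists, since there are $4g-2\ge6$ triangles. The claim follows.

Now take a representative with $k\ge3$ zero corners. If some edge has
weight zero, the multicurve misses the curve formed by that edge.
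Otherwise the zero corners lie in different triangles. Deleting them
from the dual track leaves a recurrent train track, whose complementary
regions are trigons and one $k$-gon around the vertex. For $k>3$ this
track is not maximal.

The laminations which miss a given curve, or are carried by a given
non-maximal track, form a closed nowhere dense cone. Rational multiples
of multicurves are dense in $\ML$. Hence the closed cones of the tracks
$\tau$ which occur with $k=3$ cover $\ML$. There are at most $(3d)^3$
such tracks. If $\M_\tau$ and $B_\tau$ denote the count and the volume
within $V(\tau)$, then
\[
\M_\tau\le\M\le\sum_\tau\M_\tau,\qquad B_\tau\le B\le\sum_\tau B_\tau .
\]
It therefore suffices to apply Lemma~\ref{round} to each $V(\tau)$ with
$a=C\Lambda$.

The track $\tau$ is connected and recurrent. It is not orientable, since
it has a complementary trigon. So any oriented branch can be joined to
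any other by a train path, and a shortest such path uses each branch at
most twice. Start with the weights on the full dual track which are $1$
on corners and $2$ on edges. Replace each of the three deleted corner
branches by such a path in $\tau$. This gives an integer point
$z\in V(\tau)$ with all branch weights between $1$ and $8$. In particular
$\M(16\Lambda)\ge2$.

The span $W$ of $V(\tau)$ is cut out of the space of edge weights by
three equations, in at most nine variables, with coefficients $0$ and
$\pm1$. There are finitely many such systems. So every point of $W$ is
within an absolute distance $C$ of an even integer point of $W$, in the
supremum norm. The set
\[
Q=2Cz+\{w\in W:\|w\|_\infty\le C\}
\]
lies in $V(\tau)$, and $\ell\le34C\Lambda$ on it by \eqref{alongG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The upper bound follows from $\N\le\M$ and Theorem~\ref{volume}. If
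$L/\Lambda$ exceeds a suitable absolute constant, then
$L'=(L-2\Lambda)/17$ is at least $L/18+C_0\Lambda$. Since $\M(L')\ge2$,
Theorem~\ref{inject} gives first $\N(L)\ge1$, and then
\[
\N(L)\ge2^{-\xi}\M(L')\ge2^{-\xi}(3d)^{-3}B\,(L/18)^d . \qedhere
\]
\end{proof}

\section{A single train track}\label{onetrack}

No metric appears in this section. Let $\OO$ be an invariant set of
multicurves, and $\OO^c$ its complement among all multicurves. The
constants do not depend on $\OO$.

\begin{theorem}\label{chart}
There are numbers $\cc(\OO)\in[0,1]$, with $\cc(\OO)+\cc(\OO^c)=1$, such
that the following holds. If $\sigma$ is a complete trivalent track,
$t\ge1$, and $A$ is a convex subset of
$\{y\in V(\sigma):\max y\le t\}$, then
\[
\#(\OO\cap A)\ge\cc(\OO)\mu(A)-Ct^{d-\kappa}.
\]
\end{theorem}

For a single orbit on a closed surface this is essentially the main
counting result of \cite{emm}. Like that paper, we combine exponential
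mixing with Margulis's thickening argument. The version below allows
punctures, and it is short because it does not need the value of
$\cc(\OO)$.

Embed $\ML$ in a Euclidean space by finitely many intersection numbers,
and write $|x|$ for the norm. The embedding is piecewise linear, hence
bi-Lipschitz on each train track cone. Let $\hat\mu$ be the cone measure
induced by $\mu$ on the unit sphere. We use the following facts about
marked integrable quadratic differentials on $S$.

\begin{enumerate}
\item[(Q1)] The vertical and horizontal laminations $(x,\eta)$ identify
the nonzero differentials with the filling pairs \cite{gm}. In period
coordinates on the generic stratum, $x$ depends only on the real part
and $\eta$ only on the imaginary part. The map from real parts to $\ML$
is piecewise linear. The lamination $x$ is a multicurve exactly when all
saddle connections have integral real part, and we normalize volume by
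this lattice, so that the map preserves volume. For $|\eta|=1$, let
$q(x,\eta)$ be the differential of area one with vertical lamination $x$
and horizontal lamination proportional to $\eta$. The Masur--Veech
measure is $dm=i(x,\eta)^{-d}d\mu(x)\,d\hat\mu(\eta)$, and it is finite
modulo $\Mod(S)$; see \cite{lm,abem}.

\item[(Q2)] For a tangent vector $v$ to the generic stratum put
$\|v\|_q=\sup|v(s)|/|q(s)|$, where $s$ ranges over the saddle
connections and $q(s)$ is the holonomy. There is $r_0>0$ such that, if
$\|v\|_q\le r_0$, then $q+v$ is defined in the stratum and
$\|\cdot\|_{q+v}=(1+O(\|v\|_q))\|\cdot\|_q$. See \cite[\S2.2]{agy} and
\cite[\S5]{ag}, applied to the orienting double cover.

\item[(Q3)] The differentials of area one with a saddle connection
shorter than $r$ have measure $O(r^2)$ in moduli space. For the others,
the Delaunay triangles have circumradius $O(1/r)$ \cite{ms}.

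\item[(Q4)] Let $g_T=\operatorname{diag}(T,1/T)$, so that
$g_Tq(x,\eta)=q(Tx,\eta)$. There is $\kappa_0>0$ such that, for
functions $\varphi,h$ on the moduli space of differentials of area one
and $T\ge1$, the covariance of $\varphi$ and $h\circ g_T$ is
$O(T^{-\kappa_0}\|\varphi\|\,\|h\|)$. Here $\|\cdot\|$ is the supremum
norm plus the Lipschitz constant along $SO(2)$-orbits. See
\cite[Theorem 1.1]{ar} and \cite[Appendix B]{agy}.
\end{enumerate}

We add two remarks. The definition of the norm gives
\begin{equation}\label{contract}
\|v\|_q\le\|Tv\|_{g_Tq}\qquad(v\text{ real},\ T\ge1).
\end{equation}
Also, $i(x,\delta)$ is the least value of $\sum|\operatorname{Re}q(s)|$
over chains of saddle connections representing $\delta$, and the flat
geodesic attains it. Along a path of unit speed for $\|\cdot\|_q$, it
therefore changes at a rate at most the flat length of $\delta$. The
same holds for $i(\eta,\delta)$ and for the flat length itself. Hence,
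for generic $q$ in a compact set of marked differentials and
$\|v\|_q\le r_0$,
\begin{equation}\label{lipschitz}
|x(q+v)-x(q)|+|\eta(q+v)-\eta(q)|\le C\|v\|_q .
\end{equation}

\begin{lemma}\label{smooth}
There is $\cc(\OO)\in[0,1]$ with the following property. Let
$f:\ML\to[0,1]$ be $1$-Lipschitz and supported in
$\Sigma=\{1/2\le|x|\le2\}$. Then, for $s\ge1$,
\[
\nu^{\OO}_s(f):=s^{-d}\sum_{x\in\OO}f(x/s)
=\cc(\OO)\mu(f)+O(s^{-\kappa}).
\]
\end{lemma}

\begin{proof}
Let $r$ be small and put $t=r^{-5}$. Let $P_\rho(q)$ be the set of real
$v$ with $\|v\|_q\le\rho$. The local density
\[
H^{\OO}_\rho(q)=
\frac{\#\{v\in P_\rho(q):\ t\,x(q+v)\in\OO\}}{t^d\vol P_\rho(q)}
\]
is $\Mod(S)$-invariant. Let $c_r(\OO)$ be the mean of
$\min(H^{\OO}_r,1)$ over moduli space.

\emph{Step 1.} Suppose that $q$ has no saddle connection shorter than
$r$. By (Q3) the altitudes of its Delaunay triangles are at least
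$r^3/C$. A real class bounded by $1$ on their edges is represented by a
piecewise constant form of size $O(r^{-3})$, so it has norm $O(r^{-3})$.
There are finitely many combinatorial types of triangulation. Hence the
lattice of (Q1), scaled by $1/t$, has covering radius $O(r^2)$ for
$\|\cdot\|_q$. It follows that $H^{\OO}_r+H^{\OO^c}_r\ge1-Cr$ at $q$.
Using (Q3) again,
\begin{equation}\label{sumone}
c_r(\OO)+c_r(\OO^c)\ge1-Cr .
\end{equation}

\emph{Step 2.} The filling pairs form an open set, and every nonzero $x$
belongs to one. So we can fix a Lipschitz function $\omega(x,\eta)\ge0$,
compactly supported in the filling pairs, with
$\int\omega(x,\eta)\,d\hat\mu(\eta)=1$ for $x\in\Sigma$. Put $F=f\omega$
and $\varphi=F\,i(x,\eta)^d$. Then $\int\varphi\,dm=\mu(f)$. We claim
that for $T\ge1$ and $0<\rho\le2r$,
\begin{equation}\label{unfold}
\int\varphi\cdot(H^{\OO}_\rho\circ g_T)\,dm\le\nu^{\OO}_{tT}(f)+Cr .
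\end{equation}

Fix $\eta$. Real parts of periods give an affine structure to the set of
$x$ for which $q(x,\eta)$ is generic. Put
$P(x)=T^{-1}P_\rho(q(Tx,\eta))$. Exchanging sum and integral gives
\[
\int F(x,\eta)H^{\OO}_\rho(q(Tx,\eta))\,d\mu(x)
=\frac1{(tT)^d}\sum_{z\in\OO/tT}\
\int_{\{v:\ v\in P(z-v)\}}\frac{F(z-v,\eta)}{\vol P(z-v)}\,dv .
\]
Let $x=z-v$ be a point where the last integrand is not zero. By
\eqref{contract} and \eqref{lipschitz}, $|z-x|\le Cr$. Hence
$i(z,\eta)/i(x,\eta)=1+O(r)$. So $q(Tz,\eta)$ is obtained from
$q(Tx,\eta)$ by adding $Tv$, which has norm at most $\rho$, and scaling
the imaginary part by $1+O(r)$. By (Q2), the norms at these two points
agree up to a factor $1+O(r)$. Therefore
\[
v\in(1+Cr)P(z),\qquad \vol P(x)\ge(1-Cr)\vol P(z).
\]
The last integral is thus at most $F(z,\eta)+Cr$, and it vanishes unless
$|z|\le3$. There are $O((tT)^d)$ such points $z$. Integrating over
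$\eta$ proves \eqref{unfold}.

\emph{Step 3.} Let $h$ be the average of $\min(H^{\OO}_r,1)$ over
rotations through angles at most $r^2$. It has mean $c_r(\OO)$, and
$\|h\|\le Cr^{-2}$. Such a rotation moves $q$ by a vector of norm at
most $r^2$, whose imaginary part does not affect $x$. So (Q2) gives
\[
h\le(1+Cr)H^{\OO}_\rho,\qquad \rho=r+Cr^2 .
\]
By \eqref{lipschitz} and proper discontinuity, the sum of the
$\Mod(S)$-translates of $\varphi$ has bounded norm. Now (Q4) and
\eqref{unfold} yield
\[
\nu^{\OO}_{tT}(f)\ge c_r(\OO)\mu(f)-Cr-Cr^{-2}T^{-\kappa_0}.
\]
The same holds for $\OO^c$. Counting lattice points in the atlas gives
$\nu^{\OO}_s(f)+\nu^{\OO^c}_s(f)=\mu(f)+O(1/s)$. Together with
\eqref{sumone}, these show that
\[
|\nu^{\OO}_s(f)-c_r(\OO)\mu(f)|\le Cr
\qquad\text{for all }s\ge r^{-5-3/\kappa_0}.
\]
Fixing one $f$ and taking $s$ large, we get
$|c_r(\OO)-c_{r'}(\OO)|\le C(r+r')$. So $c_r(\OO)=\cc(\OO)+O(r)$ for some
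$\cc(\OO)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chart}]
Adding the estimates of Lemma~\ref{smooth} for $\OO$ and $\OO^c$ gives
$\cc(\OO)+\cc(\OO^c)=1$. There are finitely many tracks $\sigma$ modulo
$\Mod(S)$, so we may fix one. Let $0<\rho\le1$. Let $f$ equal
$\min(1,\rho^{-1}\dist(\cdot,\partial(A/t)))$ on $A/t$, and zero
elsewhere. It is $C/\rho$-Lipschitz, and $\mu(f)\ge\mu(A/t)-C\rho$ by
convexity. Use a partition of unity to cut $f$ into pieces supported in
the shells $2^{-k}\Sigma$. Discard the pieces with $2^{-k}t<1$, and apply
Lemma~\ref{smooth} to the others with $s=2^{-k}t$. This gives
\[
\#(\OO\cap A)\ge\cc(\OO)\mu(A)-C\rho t^d-C\rho^{-1}t^{d-\kappa}.
\]
Take $\rho=t^{-\kappa/2}$.
\end{proof}

\section{Arbitrary metrics}\label{arbitrary}

When the metric degenerates, the ball $\{\ell\le L\}$ may be very long
and thin in the charts of the atlas, and the error term of
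Theorem~\ref{chart} then exceeds its volume. We shall split the tracks
until most of the ball lies in charts where it is nearly round.

Rescale the metric so that $\Lambda=1$. There are finitely many
possibilities, up to homeomorphism, for the graph $G$ of
Section~\ref{multi}. Pulling back $X$ by a mapping class changes none of
the quantities in Theorem~\ref{thmB}, so we may assume that $G$ belongs
to a fixed finite list. By \eqref{alongG}, \emph{every fixed multicurve
now has length bounded independently of $X$}. In particular,
Lemma~\ref{round} applies with $a=C$ to each cone of the atlas. As these
cones have disjoint interiors,
\begin{equation}\label{total}
\M(L)\le B\,(L+C)^d .
\end{equation}

We first show that few laminations are almost disjoint from a short
curve. The passage to an isolated curve follows an idea of Kerckhoff,
Masur and Smillie \cite{kms}; see also Minsky and Weiss \cite{mw}.

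\begin{lemma}\label{rare}
Let $H\ge1$ and $m,L>0$, and put $\theta=mH/L$. Consider the laminations
$x$ with $\ell(x)\le L$ for which some curve $\alpha$ has
$\ell(\alpha)\le H$ and $i(x,\alpha)\le m$. They form a set of measure at
most $C\theta^\kappa BL^d$.
\end{lemma}

\begin{proof}
Put $K=\theta^{-1/(2J)}$. We may assume that $K\ge4J$, since otherwise
the bound is trivial. For $0\le j\le J$ put $H_j=(2J)^jH$, $m_j=K^jm$
and
\[
\F_j(x)=\{\alpha:\ \ell(\alpha)\le H_j,\ i(x,\alpha)\le m_j\}.
\]
For $x$ in our set these families are nonempty and increasing. So
$\F_j(x)^\perp=\F_{j+1}(x)^\perp$ for some $j<J$. Apply
Lemma~\ref{dichotomy} to $\F_j(x)$. The first alternative gives
$\ell(x)\le C\theta^{1/2}L$, which holds on a set of measure
$C\theta^{d/2}BL^d$. The second gives a curve $\beta$ with
\begin{equation}\label{isolated}
\ell(\beta)\le H_{j+1},\qquad i(x,\beta)\le2Jm_j,\qquad
\beta\in\F_{j+1}(x)^\perp .
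\end{equation}

Fix finitely many curves which fill $S$, so that $\beta$ crosses one of
them. Fix $j$ and one such curve $\delta$; recall that
$\ell(\delta)\le C$. It suffices to bound the measure of the set $Z$ of
those $x$ with $\ell(x)\le L$ for which \eqref{isolated} holds for some
$\beta$ crossing $\delta$.

Consider one orbit $(x^s)$ of the twist flow about $\delta$. For $\beta$
crossing $\delta$, let $Z_\beta$ be the set of times $s$ such that
$\ell(x^s)\le L$ and \eqref{isolated} holds for $x^s$ and $\beta$. By
Theorem~\ref{twist},
\[
\diam Z_\beta\le4Jm_j/i(\delta,\beta).
\]
If $Z_\beta$ is not empty, choose $s_\beta\in Z_\beta$, and let $I_\beta$
be the interval about $s_\beta$ of radius
$\rho_\beta=m_{j+1}/(4i(\delta,\beta))$. Then
$|Z_\beta|\le(8J/K)|I_\beta|$.

Suppose that $I_\beta$ meets $I_{\beta'}$, with
$\rho_\beta\ge\rho_{\beta'}$. By Theorem~\ref{twist},
\[
i(x^{s_{\beta'}},\beta)\le2Jm_j+2\rho_\beta\,i(\delta,\beta)\le m_{j+1}.
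\]
So $\beta\in\F_{j+1}(x^{s_{\beta'}})$, and $\beta'$ is disjoint from
$\beta$ by \eqref{isolated}. Hence no point lies in more than $\xi$ of
the intervals. Moreover $\rho_\beta\le m_J\le L$, so $\ell(x^s)\le CL$ on
$I_\beta$. Therefore
\[
|\{s:x^s\in Z\}|\le\frac{8J\xi}{K}\,|\{s:\ell(x^s)\le CL\}| .
\]
Almost every lamination crosses $\delta$, so Fubini's theorem gives
$\mu(Z)\le CK^{-1}BL^d$.
\end{proof}

\begin{lemma}\label{tiles}
For every $L>0$, almost all of $\ML$ is covered by disjoint open sets,
called \emph{tiles}, with the following properties. Each tile has the
form $LP$, where $P$ is a convex polytope in
$\{y\in V(\sigma):\max y<1\}$, and $\sigma$ is obtained by splitting a
track of the atlas. Modulo $\Mod(S)$, the pairs $(\sigma,P)$ belong to a
finite list which does not depend on $L$. If $\sigma$ is not in the
atlas, then $\max y>1/3$ on $P$.
\end{lemma}

\begin{proof}
Given $x\in V(\tau)$, with $\tau$ in the atlas, keep splitting large
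branches of weight greater than $L$, in the direction dictated by $x$.
For almost every $x$, no central split occurs, no weight equals $L$, and
every half-leaf is dense. The process then stops. Otherwise some cusp
would be unzipped along a whole half-leaf, and all weights would tend to
zero. A branch of greatest weight is large, so all weights on the final
track $\sigma$ are less than $L$.

Define the tile of $x$ to be the set of positive $y\in V(\sigma)$ with
$\max y<L$ for which each branch that was split had weight greater than
$L$ at that moment. Two large branches share no switch, so their splits
commute and do not affect each other's weights. Hence any two maximal
sequences of splits for $x$ differ by such commutations. They lead to
the same track and the same inequalities. Thus almost every point of a
tile determines that same tile, and distinct tiles are disjoint.

When a branch $e$ is split, give its name to the new diagonal. Its old
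weight is the sum of the new weights of $e$ and of two neighbors $b$ and
$c$, and no other weight changes. If one of $e,b,c$ is split later, the
inequality for the later split implies the inequality for this one. If
not, this inequality reads $y_e+y_b+y_c>L$ in the final weights. So the
tile is cut out of $\{0<y<L\}$ by inequalities of this last form, and the
last split always contributes one. Since there are finitely many
$\sigma$ modulo $\Mod(S)$, the lemma follows.
\end{proof}

Let $E$ be the number of branches of these tracks, and let $D>2$. Call a
tile \emph{good} if $\ell(y)\le C_1D^E\max y$ on $V(\sigma)$.

\begin{lemma}\label{good}
For a suitable $C_1$, the part of $\{\ell\le L\}$ lying in no good tile
has measure at most $CD^{-\kappa}BL^d$.
\end{lemma}

\begin{proof}
A tile whose track is in the atlas is good if $C_1$ is large. Let $x$,
with $\ell(x)\le L$, lie in another tile, whose track $\sigma$ comes
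from $\tau$. Put $u_j=LD^{-j}/3$. For some $j$ with $0\le j\le E$, no
weight of $x$ on $\sigma$ lies in $[u_{j+1},u_j)$. Call a branch
\emph{heavy} if its weight is at least $u_j$. Heavy branches exist by
Lemma~\ref{tiles}. As $D>2$, the switch conditions show that a heavy
branch continues into a heavy branch at each end.

Let $\sigma'$ be a component of the union of the heavy branches, and let
$Z$ be its regular neighborhood. Then $\sigma'$ contains a closed train
path, which is neither trivial nor peripheral. So $(*)$ applies to $Z$.

We claim that $Z$ has a spine $\Gamma$, drawn from a finite list for each
$\sigma'\subset\sigma$, which is isotopic to a graph of length at most
$C(\ell(x)/u+1)$. Here $u$ is the least weight of $x$ on $\sigma'$. The
claim is unchanged by scaling $x$, so in proving it we may assume, by
approximation, that $x$ is integral.

Perform each split so that the diagonal runs the whole length of the old
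branch. Then $\delta_\tau$ still crosses every branch of $\sigma$ along
a tie. For each branch $b$ of $\sigma'$, choose one such tie
$I_b\subset\delta_\tau$. The multicurves $x$ and $\delta_\tau$ are in
minimal position, so we may assume that they are taut. If two branches
$b,b'$ of $\sigma'$ follow one another at a switch, then at least $u$
disjoint segments of $x$ run through that switch from $I_b$ to $I_{b'}$.
Choose the shortest; its length is at most $\ell(x)/u$. The chosen ties
and segments form a spine $\Gamma$ of $Z$, and $\ell(\delta_\tau)\le C$.
This proves the claim.

For the original $x$ we have $u\ge u_j$, so $|\Gamma|\le CD^j$. Suppose
that $\Gamma$ is a filling graph. There are finitely many pairs
$(\sigma,\Gamma)$ up to homeomorphism, so each of the multicurves
spanning the extreme rays of $V(\sigma)$ has length at most $C|\Gamma|$.
By convexity the tile is good, if $C_1$ is large.

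Otherwise, by $(*)$, some component $\alpha$ of $\partial Z$ is a curve.
It has $\ell(\alpha)\le2|\Gamma|\le CD^j$. It crosses only branches that
are not heavy, each at most twice, so $i(x,\alpha)\le CLD^{-j-1}$. Thus
$x$ lies in one of $E+1$ sets to which Lemma~\ref{rare} applies with
$\theta=C/D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By \eqref{total} we may assume that $L$ is large. The good tiles are
disjoint and lie in $\{\ell\le C_1D^EL\}$. By Lemma~\ref{tiles}, each has
measure at least $L^d/C$. So there are at most $CD^{Ed}B$ of them.

The intersection of a tile with $\{\ell\le L\}$ is convex. Apply
Theorem~\ref{chart} to it with $t=L$, sum over the good tiles, and use
Lemma~\ref{good}. This gives
\[
\#\{x\in\OO:\ell(x)\le L\}\ge
\bigl(\cc(\OO)-CD^{-\kappa}-CD^{Ed}L^{-\kappa}\bigr)BL^d .
\]
Taking $D=L^{\kappa/(2Ed)}$ proves the lower bound, with a smaller
exponent. For the upper bound, subtract the lower bound for $\OO^c$ from
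\eqref{total}.
\end{proof}

\section{Examples and sharpness}\label{examples}

\begin{theorem}\label{lambda}
If $S$ is closed, then $\Lambda(X)\le4g\diam X$. If $X$ is a complete
hyperbolic metric of finite area, then, with an absolute constant $C$,
\[
\Lambda(X)\le C\Bigl(d+\sum_{\ell(\alpha)<1}\log\frac1{\ell(\alpha)}\Bigr).
\]
\end{theorem}

\begin{proof}
Both bounds are standard. For the first, approximate $X$ by an analytic
metric, so that the cut locus of a point is a finite graph. Take a point
on each of the $2g$ edges outside a spanning tree. The two minimal
geodesics to each of these points together cut $S$ into a disk.

For the second, remove the cusps and the collars of short geodesics,
truncated where their boundaries have length comparable to $1$. What
remains has bounded geometry and area $O(d)$, so it has a triangulation
with $O(d)$ edges of bounded length. Add one arc across each collar.
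\end{proof}

The first bound and Theorem~\ref{thmB} give \eqref{closedcase}.

\begin{proof}[Proof of estimate \eqref{thickcase}]
Here $\Lambda\le C_\epsilon d$. Theorem~\ref{volume} with $L=0$ gives
$B\ge(C\Lambda)^{-d}$, with $C$ absolute. In the other direction, every
simple closed geodesic passes within distance $1$ of one of
$C_\epsilon d$ points of injectivity radius at least $1/C_\epsilon$.
Comparing areas in $\mathbb H^2$ gives $\N(L)\le C_\epsilon de^L$. Hence
\[
e^{-2L}\M(L)\le\prod_\gamma\bigl(1-e^{-2\ell(\gamma)}\bigr)^{-1}
\le C_\epsilon^{\,d},
\]
the product being over all curves. Theorem~\ref{volume} with $L=d$ now
gives $B\le(C_\epsilon/d)^d$. Apply Theorem~\ref{thmA}.
\end{proof}

The uniformity also allows us to treat lengths below $\Lambda$. Let $X$
be hyperbolic, possibly with geodesic boundary, and consider the union of
the geodesics representing the curves of length at most $L$. Each
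component is either a single geodesic, or fills a subsurface $Y$ with
geodesic boundary. Let $\Phi(L)$ be the number of components of the first
kind, plus the sum of $B(Y)L^{d(Y)}$ over those of the second kind.

\begin{corollary}
For every hyperbolic $X$ and every $L>0$,
\[
C^{-1}\N(L)\le\Phi(L)\le C\,\N(CL).
\]
\end{corollary}

\begin{proof}
Each $Y$ is filled by boundedly many curves of length at most $L$, so
$\Lambda(Y)\le CL$. By Theorem~\ref{thmA}, $B(Y)L^{d(Y)}$ is comparable
to $\N(C'L,Y)$ for a suitable $C'\ge1$. Sum over the components.
\end{proof}

\begin{theorem}\label{sharp}
There is $c>0$ with the following property. For every $R\ge1$ there are
arbitrarily large $L$, and hyperbolic metrics $X$ on $S$ with
$L\ge R\Lambda(X)$, such that
\[
\left|\frac{\N(L,X)}{B(X)L^d}-\cc\right|\ge cR^{-\xi-1}.
\]
\end{theorem}

\begin{proof}
Let $X_\epsilon$ be the metric of finite area in which all the curves of
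a pants decomposition have length $\epsilon$ and twist zero. Put
$w=2\log(1/\epsilon)$, so that $\Lambda\le Cw$ for small $\epsilon$. By
\cite[Lemma 7.2]{crs}, the curve with Dehn--Thurston coordinates
$(m_i,t_i)$ has length
\[
w|m|+\epsilon\sum_i|t_i|+O(|m|),\qquad |m|=\sum_im_i .
\]
When all $m_i$ are positive, connectedness depends only on the residues
of $t_i$ modulo $m_i$. Let $p(m)$ be the proportion of residues giving a
connected curve, with $p(m)=0$ if $m$ is not admissible. If $m_i=0$, a
connected curve has $|t_i|\le1$, and such curves are negligible in what
follows. Thus, for fixed $u>0$, as $\epsilon\to0$,
\[
(\epsilon/w)^\xi\,\N(uw,X_\epsilon)\longrightarrow
P(u)=\frac{2^\xi}{\xi!}\sum_{|m|<u}p(m)(u-|m|)^\xi .
\]
Some curve crosses all the pants curves, so $P(u)>0$ for large $u$. By
Theorem~\ref{thmA} we can pass to a sequence along which
$(\epsilon/w)^\xi B(X_\epsilon)w^d$ tends to a limit $b\in(0,\infty)$.
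For $L=uw$, the ratio in the theorem then tends to $P(u)/(bu^d)$.

For a positive integer $k$, the function $P$ is a polynomial of degree at
most $\xi$ on $[k,k+1]$. As $d\ge\xi+1$, the finite difference of order
$\xi+1$ and step $1/(\xi+1)$ of $P(u)-\cc bu^d$ on this interval has
absolute value at least $cbk^{d-\xi-1}$. Hence
$|P(u)/(bu^d)-\cc|\ge ck^{-\xi-1}$ for some $u\in[k,k+1]$. Take
$k=\lceil CR\rceil$.
\end{proof}

\section{Conclusions and questions}

For a fixed topology, Theorems~\ref{thmB} and~\ref{sharp} determine the
range in which the asymptotic formula holds uniformly, and show that the
convergence is polynomial. They do not determine the exponent. Our
$\kappa$ depends on the rate of mixing of the Teichm\"uller flow and is
not explicit.

The dependence on the topology is less well understood. The exponential
loss in Theorem~\ref{thmA} is real for punctured spheres. For closed
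surfaces, however, the density $\cc$ is of order $g^{-1/2}$
\cite{dgzz3}. It is natural to ask whether $\N(L,X)$ is then comparable
to $g^{-1/2}B(X)L^d$ as soon as $L/\Lambda$ exceeds a fixed power of $g$.
We have not been able to prove this. The method of
Section~\ref{connected} multiplies lengths by a constant, and so cannot
avoid an exponential loss.

\end{document}
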